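\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{introA}{Theorem \ref{thm:model}}
\newtheorem*{introB}{Theorem \ref{thm:euler}}
\newtheorem*{introC}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}

\title{Limit holonomy and almost nonnegative curvature operator}
\author{Claude}
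\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To a sequence of closed Riemannian $n$-manifolds with almost nonnegative curvature operator we attach a compact group $K\subset \Or(n)$, its limit holonomy. The real homotopy types of the manifolds are small deformations of the algebra of $K$-invariant exterior forms. No lower volume bound and no upper curvature bound is assumed. Our main application is that $(\CP^2\#\CP^2)\times T^{n-4}$, which carries a metric of nonnegative sectional curvature, does not admit almost nonnegative curvature operator. Hence the classes of manifolds with almost nonnegative sectional curvature and with almost nonnegative curvature operator differ precisely in dimensions $n\ge 4$.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsection*{In a few words}

Let $M$ be a closed Riemannian $n$-manifold whose curvature operator $\cR$ is nonnegative. By a theorem of Gallot and Meyer \cite{GM}, its harmonic forms are parallel. Parallel transport therefore gives a quasi-isomorphism of dg algebras
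\[ (\Lambda^\bullet\R^n)^{\mathrm{Hol}(M)}\longrightarrow \Omega^\bullet(M), \]
and the real homotopy type of $M$ can be read off from a compact group.

We show that a version of this statement survives when $\cR$ is only almost nonnegative, however badly the metrics collapse. The holonomy group is replaced by a group which exists only in the limit, and the algebra of invariants has to be deformed slightly. This is rigid enough to exclude manifolds of nonnegative sectional curvature, see Theorem \ref{thm:main} in \S\ref{sub:four}.

\subsection*{In more words}

Consider the following conditions on a closed manifold $M$.

\begin{center}
\begin{tabular}{|c|l|}
\hline
{\bf ANSC} & for every $\varepsilon>0$ there is a metric with $\diam\le 1$ and $\sec\ge-\varepsilon$\\
{\bf ANCO} & for every $\varepsilon>0$ there is a metric with $\diam\le 1$ and $\cR\ge-\varepsilon$\\
\hline
\end{tabular}
\end{center}

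The second condition was studied by Herrmann, Sebastian and Tuschmann \cite{HST} and by Lott \cite{Lott14}. It implies the first, and for $n\le 3$ the two agree because all bivectors are decomposable. A basic problem, going back to these papers, is to tell the two classes apart. To our knowledge, no manifold was known to be {\bf ANSC} without being {\bf ANCO}.

The known restrictions are of three kinds. The Bochner technique gives $b_p(M)\le\binom np$ for {\bf ANCO} manifolds, see \cite{Berard}, but no {\bf ANSC} manifold is known to violate this bound. Huang and Tan \cite{HT} and Cai \cite{Cai} constrain the Euler characteristic, assuming $b_1>0$ and an upper curvature bound respectively. Finally, Bamler, Cabezas-Rivas and Wilking \cite{BCW} show by Ricci flow that $M$ admits a metric with $\cR\ge0$ if the volumes stay bounded away from zero. This last conclusion fails under collapse, even for simply connected manifolds \cite{HST}.

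Our first result holds without any such assumptions.

\begin{introA}
Let $(M_i,g_i)$ be closed connected $n$-manifolds with $\diam\le1$ and $\cR\ge-\varepsilon_i$, where $\varepsilon_i\to0$. After passing to a subsequence, there are a closed subgroup $K\subset\Or(n)$ and unital $C_\infty$-structures $(m^i_l)_{l\ge1}$ on $A=(\Lambda^\bullet\R^n)^K$ such that $(A,m^i)$ is quasi-isomorphic to $\Omega^\bullet(M_i)$ and
\[ m^i_2\to\wedge,\qquad m^i_l\to0\quad\text{for } l\neq2. \]
\end{introA}

The idea is that eigenforms with small eigenvalue are almost parallel, and that this property is preserved by every $\Or(n)$-equivariant algebraic operation. The first half of this is classical, see \cite{Berard,ACGR,AS}. Lott \cite{Lott02} described small eigenvalues under two-sided curvature bounds by means of flat superconnections.

The Euler characteristic of $M_i$ equals that of $A$, but this says nothing about a product with a torus, where both vanish. In that case we twist the model by a family of flat connections, and recover the Euler characteristic of the other factor as a multiplicity.

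\begin{introB}
Suppose that each $M_i$ is diffeomorphic to $N\times T^k$, with an arbitrary metric as above. Then $K$ fixes pointwise a $k$-dimensional subspace of $\R^n$ whose orthogonal complement $W$ satisfies
\[ \chi(N)=\sum_p(-1)^p\dim(\Lambda^pW)^K. \]
\end{introB}

Together these theorems solve the problem stated above in every dimension.

\begin{introC}
Let $N$ be a closed oriented $4$-manifold with $b_1(N)=0$. If $N\times T^k$ is {\bf ANCO} for some $k\ge0$, then $b_2^+(N),\,b_2^-(N)\in\{0,1,3\}$. In particular, for every $n\ge4$ the manifold
\[(\CP^2\#\CP^2)\times T^{n-4}\]
admits nonnegative sectional curvature but is not {\bf ANCO}.
\end{introC}

The value $2$ is missing because a subgroup of $\SO(3)$ that fixes a plane pointwise is trivial. A similar mechanism, based on the Clifford product, appears in the work of Kangasniemi \cite{Kangasniemi} on uniformly quasiregular maps.

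We should also say what is not proved here. Our examples are simply connected only for $n=4$. Moreover, the Bott--Grove--Halperin conjecture predicts that simply connected {\bf ANCO} manifolds are rationally elliptic, and we do not prove this. We reduce it to four homeomorphism types in dimension four (Corollary \ref{cor:four}). When $\chi\neq0$, we bound the homology of the loop space in terms of $K$ (Corollary \ref{cor:loops}).

\subsection*{Organization of the paper}

In \S\ref{sec:prelim} we collect estimates for the heat flow on forms and recall homotopy transfer. The limit holonomy is constructed in \S\ref{sec:holonomy}. In \S\ref{sec:flat} we transfer flat connections to the resulting model and prove Theorem \ref{thm:euler}. The topological consequences are drawn in \S\ref{sec:applications}. Appendix \ref{app} contains a lemma on Koszul complexes which is needed in \S\ref{sec:flat}.

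\subsubsection*{Conventions}
\begin{itemize}
\item Manifolds are smooth, closed and connected. All $L^p$-norms refer to the Riemannian measure $\mu$, normalized to have total mass $1$.
\item We write $\Lambda=\Lambda^\bullet\R^n$ and regard a differential form as an equivariant $\Lambda$-valued function on the orthonormal frame bundle. Thus an $\Or(n)$-equivariant map $\Lambda^{\oplus r}\to\Lambda$ can be applied pointwise to an $r$-tuple of forms.
\item $\Delta=dd^*+d^*d$ is the Hodge Laplacian. We write $T_t=e^{-t\Delta}$ on forms and $P_t=e^{-t\Delta}$ on functions.
\item In \S\ref{sec:prelim} the letter $C$ denotes constants that depend only on $n$. From \S\ref{sec:holonomy} on, it denotes constants that do not depend on the index $i$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

In \S\ref{sub:bochner} and \S\ref{sub:heat}, $M$ is a Riemannian $n$-manifold with $\diam\le1$ and $\cR\ge-\varepsilon$, where $0\le\varepsilon\le1$.

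\subsection{The Bochner formula}\label{sub:bochner}

At a point of $M$, let $\{\xi_\beta\}$ be an orthonormal eigenbasis of $\cR$, with eigenvalues $\lambda_\beta$. The $\xi_\beta$ act on forms through the identification $\Lambda^2\R^n\cong\mathfrak{so}(n)$. The Weitzenb\"ock formula \cite{GM,PW} reads
\begin{equation}\label{eq:weitz}
\Delta=\nabla^*\nabla+q,\qquad \langle qs,s\rangle=\sum_\beta\lambda_\beta|\xi_\beta s|^2 .
\end{equation}

\begin{definition}
The energy of a form $s$ is
\[ \cE(s)=\int_M\Big(|\nabla s|^2+\sum_\beta(\lambda_\beta+\varepsilon)|\xi_\beta s|^2\Big)\,d\mu. \]
\end{definition}

Every term of the integrand is nonnegative, and (\ref{eq:weitz}) gives
\begin{equation}\label{eq:energy}
\langle\Delta s,s\rangle_{L^2}\le\cE(s)\le\langle\Delta s,s\rangle_{L^2}+C\varepsilon\|s\|_2^2 .
\end{equation}

\subsection{The heat flow}\label{sub:heat}

Since $\mathrm{Ric}\ge-(n-1)$ and $\diam\le1$, the eigenvalue and heat kernel estimates of Li and Yau \cite{LY80,LY86} give, for every function $f$,
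\begin{equation}\label{eq:LY}
\Big\|f-\int_Mf\,d\mu\Big\|_2\le C\|df\|_2,\qquad \|P_1f\|_\infty\le C\|f\|_1 .
\end{equation}
These constants do not involve the volume, because $\mu$ is normalized. The next lemma follows from the usual semigroup interpolation, as in \cite{Bakry}.

\begin{lemma}\label{lem:heat}
For every form $s$ and $0<t\le1$ we have $|T_ts|^2+t\,|d^*T_ts|^2\le C\,P_t|s|^2$. Consequently
\[ \|T_1s\|_\infty+\|d^*T_1s\|_\infty\le C\|s\|_2,\qquad \|d^*T_ts\|_\infty\le Ct^{-1/2}\|s\|_\infty . \]
\end{lemma}

\begin{proof}
For $0\le\tau\le t$ put $u_\tau=T_{t-\tau}s$ and $\phi(\tau)=P_\tau|u_\tau|^2$. By (\ref{eq:weitz}),
\[ \phi'(\tau)=2P_\tau\big(|\nabla u_\tau|^2+\langle qu_\tau,u_\tau\rangle\big)\ge2P_\tau|\nabla u_\tau|^2-C\phi(\tau). \]
Integration yields
\begin{equation}\label{eq:BE}
|T_ts|^2+\int_0^tP_\tau|\nabla u_\tau|^2\,d\tau\le C\,P_t|s|^2 .
\end{equation}
The operator $d^*$ commutes with the heat flow. Applying (\ref{eq:BE}) to the form $d^*u_\tau$ at time $\tau$, we find
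\[ |d^*T_ts|^2=|T_\tau d^*u_\tau|^2\le C\,P_\tau|d^*u_\tau|^2\le C\,P_\tau|\nabla u_\tau|^2 . \]
Integrating over $\tau$ and using (\ref{eq:BE}) again proves the pointwise estimate. The other two follow from it and (\ref{eq:LY}).
\end{proof}

\subsection{Contractions}\label{sub:contractions}

\begin{definition}
A contraction of a cochain complex $(\Omega,d)$ onto a complex $A$ consists of chain maps $\iota:A\to\Omega$ and $\pi:\Omega\to A$ and an operator $h$ of degree $-1$ such that
\[ \pi\iota=1,\qquad dh+hd=1-\iota\pi,\qquad h\iota=0,\qquad \pi h=0,\qquad h^2=0. \]
\end{definition}

We use two standard facts about a contraction.

\medskip\noindent{\bf Homotopy transfer} \cite{Merkulov,CG}. Suppose that $\Omega$ is a commutative dg algebra and $1\in\iota(A)$. Define multilinear maps on $A$ by $f_1=\iota$ and, for $l\ge2$,
\begin{equation}\label{eq:trees}
p_l=\sum_{j=1}^{l-1}\pm\, f_j\wedge f_{l-j},\qquad f_l=\pm\, h\,p_l .
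\end{equation}
For suitable universal signs, $m_1=\pi d\iota$ and $m_l=\pi p_l$ form a unital $C_\infty$-structure on $A$ with $m_2(x,y)=\pi(\iota x\wedge\iota y)$, and $(f_l)$ is a quasi-isomorphism from $A$ to $\Omega$.

\medskip\noindent{\bf Perturbation lemma} \cite{Crainic}. Let $\alpha$ be an operator of degree $1$ on $\Omega$ such that $(d+\alpha)^2=0$ and $1+h\alpha$ is invertible. Then
\begin{equation}\label{eq:HPL}
\delta=\pi d\iota+\pi\alpha(1+h\alpha)^{-1}\iota
\end{equation}
is a differential on $A$, and $(1+h\alpha)^{-1}\iota:(A,\delta)\to(\Omega,d+\alpha)$ is a quasi-isomorphism.

\section{Small eigenforms and limit holonomy}\label{sec:holonomy}

We fix Riemannian $n$-manifolds $(M_i,g_i)$ with $\diam\le1$ and $\cR\ge-\varepsilon_i$, where $0\le\varepsilon_i\le1$ and $\varepsilon_i\to0$. We pass to subsequences without changing notation.

\subsection{Almost parallel sequences}

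\begin{definition}
A sequence of forms $s_i\in\Omega^\bullet(M_i)$ is almost parallel if $\|s_i\|_\infty$ is bounded and $\cE(s_i)\to0$. A sequence of $r$-tuples is almost parallel if each of its components is.
\end{definition}

\begin{remark}\label{rem:eigen}
Eigenforms $s_i$ with $\|s_i\|_2=1$ and eigenvalues $\nu_i\to0$ form an almost parallel sequence. Indeed, $s_i=e^{\nu_i}T_1s_i$ is bounded by Lemma \ref{lem:heat}, and $\cE(s_i)\to0$ by (\ref{eq:energy}).
\end{remark}

\begin{lemma}\label{lem:parallel}
Let $s_i$ be an almost parallel sequence of $r$-tuples.
\begin{enumerate}
\item If $\Phi:\Lambda^{\oplus r}\to\Lambda$ is an $\Or(n)$-equivariant polynomial map, then $\Phi(s_i)$ is almost parallel.
\item After passing to a subsequence, there is $a\in\Lambda^{\oplus r}$ such that $\int F(s_i)\,d\mu\to F(a)$ for every $\Or(n)$-invariant polynomial $F$ on $\Lambda^{\oplus r}$.
\end{enumerate}
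\end{lemma}

\begin{proof}
The chain rule and the equivariance of $\Phi$ give
\[ \nabla_X\Phi(s)=D\Phi_s(\nabla_Xs),\qquad \xi\,\Phi(s)=D\Phi_s(\xi s)\quad\text{for }\xi\in\mathfrak{so}(n). \]
Both $\Phi$ and $D\Phi$ are bounded along $s_i$. Since the coefficients $\lambda_\beta+\varepsilon_i$ are nonnegative, $\cE(\Phi(s_i))$ is at most a constant times the sum of the energies of the components of $s_i$. This proves the first claim.

For the second, let $F_1,\dots,F_m$ generate the algebra of invariant polynomials. By the first claim $\|dF_j(s_i)\|_2\to0$. By (\ref{eq:LY}) we may pass to a subsequence for which there are constants $c_j$ with $\|F_j(s_i)-c_j\|_2\to0$. Choose $x_i\in M_i$ minimizing $\sum_j|F_j(s_i)-c_j|^2$, and choose an orthonormal frame at $x_i$. Along a further subsequence, the values of $s_i$ in these frames converge to some $a$, and $F_j(a)=c_j$. The functions $F_j(s_i)$ are uniformly bounded, so $\|F(s_i)-F(a)\|_2\to0$ for every polynomial $F$ in the $F_j$.
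\end{proof}

\subsection{The group}

\begin{proposition}\label{prop:group}
After passing to a subsequence, there are a closed subgroup $K\subset\Or(n)$, a number $\gamma>0$ and degree-preserving linear maps
\[ \iota_i:A=\Lambda^K\longrightarrow\Omega^\bullet(M_i) \]
with the following properties.
\begin{enumerate}
\item The map $\iota_i$ is an $L^2$-isometry onto the span $E_i$ of the eigenforms with eigenvalue less than $\gamma$. These eigenvalues tend to $0$, and $\|\iota_ix\|_\infty\le C|x|$.
\item For every equivariant polynomial map $\Phi:\Lambda^{\oplus m}\to\Lambda$ and all $x_1,\dots,x_m\in A$,
\[ \big\|\Phi(\iota_ix_1,\dots,\iota_ix_m)-\iota_i\Phi(x_1,\dots,x_m)\big\|_2\to0 . \]
\end{enumerate}
If the $M_i$ are orientable, then $K\subset\SO(n)$.
\end{proposition}

\begin{proof}
By a diagonal argument we may assume that, for all $p$ and $j$, the $j$-th eigenvalue of $\Delta$ on $p$-forms converges in $[0,\infty]$. Call the pair $(p,j)$ small if the limit is $0$.

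Given $r$ small pairs, choose corresponding orthonormal eigenforms $e_i=(e_{i1},\dots,e_{ir})$. By Remark \ref{rem:eigen} and Lemma \ref{lem:parallel}, a subsequence has a limit $a=(a_1,\dots,a_r)$. Inner products of homogeneous components are invariant polynomials. Hence the $a_j$ are orthonormal, and $a_j$ has the same degree as $e_{ij}$. In particular $r\le2^n$.

So there are only finitely many small pairs, and we now let $e_i$ correspond to all of them. There is $\gamma>0$ such that, for large $i$, the eigenvalues less than $\gamma$ are exactly the small ones. Let $K$ be the stabilizer of $a$ and let $A'\subset\Lambda^K$ be the span of the $a_j$. Define $\iota_i:A'\to E_i$ by $\iota_ia_j=e_{ij}$. Property 1 holds for $A'$.

Let $\Psi:\Lambda^{\oplus r}\to\Lambda$ be an equivariant polynomial map and put $s_i=\Psi(e_i)$. Denote by $s_i^\perp$ the component of $s_i$ orthogonal to $E_i$. By (\ref{eq:energy}) and the first part of Lemma \ref{lem:parallel},
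\[ \gamma\|s_i^\perp\|_2^2\le\langle\Delta s_i,s_i\rangle_{L^2}\le\cE(s_i)\to0 . \]
By the second part, $\langle s_i,e_{ij}\rangle_{L^2}\to\langle\Psi(a),a_j\rangle$ and
\[ \|s_i^\perp\|_2^2=\|s_i\|_2^2-\sum_j\langle s_i,e_{ij}\rangle_{L^2}^2\longrightarrow|\Psi(a)|^2-\sum_j\langle\Psi(a),a_j\rangle^2 . \]
We conclude that
\begin{equation}\label{eq:closed}
\Psi(a)\in A'\qquad\text{and}\qquad\|\Psi(e_i)-\iota_i\Psi(a)\|_2\to0 .
\end{equation}

Now let $b\in\Lambda^K$. The rule $ga\mapsto gb$ defines a continuous equivariant map on the compact orbit $\Or(n)a$. Approximate it uniformly by polynomial maps and average these over $\Or(n)$. This produces equivariant polynomial maps $\Psi$ with $\Psi(a)$ arbitrarily close to $b$. Thus $b\in A'$ by (\ref{eq:closed}), and $A'=\Lambda^K$.

Property 2 is a special case of (\ref{eq:closed}), since each $x_l$ is a linear combination of the $a_j$. Finally, if $M_i$ is orientable then $E_i$ contains the volume form. Hence $A^n\neq0$, which means that $K\subset\SO(n)$.
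\end{proof}

\begin{definition}
We call $K$ the limit holonomy of the subsequence.
\end{definition}

\begin{remark}
For a constant sequence with $\cR\ge0$, the algebra $A$ is the algebra of parallel forms. In general $K$ is not the holonomy group of any $g_i$, and $E_i$ contains forms that are not harmonic. Both phenomena occur for Berger spheres collapsing to $S^2$. The unit $1$-form dual to the Hopf field has an eigenvalue tending to $0$, and $K=\SO(2)\subset\SO(3)$.
\end{remark}

\subsection{The real homotopy type}

Since $d$ commutes with $\Delta$, the space $E_i$ is a subcomplex of $\Omega^\bullet(M_i)$. Let $\pi_i:\Omega^\bullet(M_i)\to A$ be the adjoint of $\iota_i$, and set
\[ h_i=d^*\Delta^{-1}(1-\iota_i\pi_i)=\int_0^\infty d^*T_t(1-\iota_i\pi_i)\,dt . \]
By Hodge theory, $(\iota_i,\pi_i,h_i)$ is a contraction of $\Omega^\bullet(M_i)$ onto $(A,\pi_id\iota_i)$.

\begin{lemma}\label{lem:h}
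The operators $h_i$ are bounded, uniformly in $i$, both on $L^2$ and on $L^\infty$. Moreover, $\|h_i(\iota_ix\wedge\iota_iy)\|_2\to0$ uniformly for $x,y$ in bounded subsets of $A$.
\end{lemma}

\begin{proof}
The norm of $h_i$ on $L^2$ is at most $\gamma^{-1/2}$. Given a form $s$, put $s^\perp=(1-\iota_i\pi_i)s$. By Proposition \ref{prop:group} we have $\|s^\perp\|_\infty\le C\|s\|_\infty$. Lemma \ref{lem:heat} bounds $\|d^*T_ts^\perp\|_\infty$ by $Ct^{-1/2}\|s\|_\infty$ for $t\le1$, and by
\[ C\|T_{t-1}s^\perp\|_2\le Ce^{-\gamma(t-1)}\|s\|_\infty \]
for $t\ge1$. Integrating over $t$ gives the bound on $L^\infty$. For the last claim, write
\[ h_i(\iota_ix\wedge\iota_iy)=h_i\big(\iota_ix\wedge\iota_iy-\iota_i(x\wedge y)\big) \]
and apply Proposition \ref{prop:group} to the wedge product. The convergence is uniform because the expression is bilinear and $A$ is finite dimensional.
\end{proof}

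\begin{theorem}\label{thm:model}
Let $(M_i,g_i)$ be closed connected $n$-manifolds with $\diam\le1$ and $\cR\ge-\varepsilon_i$, where $\varepsilon_i\to0$. After passing to a subsequence, there are a closed subgroup $K\subset\Or(n)$ and unital $C_\infty$-structures $(m^i_l)_{l\ge1}$ on $A=(\Lambda^\bullet\R^n)^K$ such that $(A,m^i)$ is quasi-isomorphic to $\Omega^\bullet(M_i)$ and
\[ m^i_2\to\wedge,\qquad m^i_l\to0\quad\text{for } l\neq2. \]
\end{theorem}

\begin{proof}
Let $K$ be the limit holonomy, and let $m^i$ be obtained by homotopy transfer along $(\iota_i,\pi_i,h_i)$. The eigenvalues of $\Delta$ on $E_i$ tend to $0$, so $m^i_1\to0$. Property 2 of Proposition \ref{prop:group} gives $m^i_2\to\wedge$.

Fix arguments in $A$. By (\ref{eq:trees}), Lemma \ref{lem:h} and induction on $l$, each $f_l$ is bounded in $L^\infty$ as $i\to\infty$. We claim that $\|f_l\|_2\to0$ for all $l\ge2$. For $l=2$ this is part of Lemma \ref{lem:h}. For $l\ge3$, every term $f_j\wedge f_{l-j}$ of $p_l$ has a factor of arity at least $2$. By induction this factor tends to $0$ in $L^2$, while the other factor is bounded in $L^\infty$. Hence $\|p_l\|_2\to0$. It follows that $\|f_l\|_2\to0$, and also that $m^i_l=\pi_ip_l\to0$.
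\end{proof}

\section{Flat connections and products with tori}\label{sec:flat}

We keep the notation of \S\ref{sec:holonomy} and assume that $M_i=N\times T^k$ as smooth manifolds. The metrics $g_i$ need not respect the product structure. In this section all coefficients are complexified.

\subsection{Transferring a family of flat connections}

The harmonic representatives of the real classes pulled back from $H^1(T^k)$ form a $k$-dimensional subspace of $E_i$. Let $\theta_{i1},\dots,\theta_{ik}$ be an $L^2$-orthonormal basis of this subspace. Along a subsequence,
\[ \pi_i\theta_{ij}\longrightarrow v_j\in A^1 . \]
The vectors $v_1,\dots,v_k\in\R^n$ are orthonormal and fixed by $K$. If $W$ is their orthogonal complement, then
\begin{equation}\label{eq:split}
A=\Lambda^\bullet(v_1,\dots,v_k)\otimes B,\qquad B=(\Lambda^\bullet W)^K .
\end{equation}

For $z\in\C^k$, let $\alpha_i(z)$ be left multiplication by the closed form $\sum_jz_j\theta_{ij}$. Then $d+\alpha_i(z)$ is a flat connection on the trivial line bundle. For $\rho>0$ consider the Banach algebra
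\[ \cO_\rho=\Big\{\sum_\nu c_\nu z^\nu\ :\ \sum_\nu|c_\nu|\rho^{|\nu|}<\infty\Big\}\subset\C[[z]] \]
of absolutely convergent power series on the polydisc $D_\rho=\{z:\max_j|z_j|\le\rho\}$.

\begin{proposition}\label{prop:family}
There are a radius $\rho>0$, independent of $i$, and elements $\delta_i\in\End^1(A)\otimes\cO_\rho$ with $\delta_i^2=0$ such that:
\begin{enumerate}
\item $\delta_i$ converges to the Koszul differential $\kappa=\sum_jz_j\,v_j\wedge(-)$ in $\End(A)\otimes\cO_\rho$.
\item The complex $(A,\delta_i(z))$ is acyclic for all $z\in D_\rho\setminus\{0\}$.
\item $H^p(A[[z]],\delta_i)\cong H^{p-k}(N;\C)$ for all $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $L\ge1$ which bounds all the numbers $\|\theta_{ij}\|_\infty$ and all the operator norms of the $h_i$ on $L^2$. Choose $\rho$ with $k\rho L^2\le\frac12$. Expanding (\ref{eq:HPL}), we define
\[ \delta_i=\pi_id\iota_i+\sum_{l\ge0}(-1)^l\,\pi_i\alpha_i(h_i\alpha_i)^l\iota_i . \]
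The $l$-th summand is homogeneous of degree $l+1$ in $z$. For $l\ge1$ its norm in $\End(A)\otimes\cO_\rho$ is at most $2^{-l}\eta_i$, where
\[ \eta_i=\rho\sum_j\ \sup_{|x|=1}\|h_i(\theta_{ij}\wedge\iota_ix)\|_2 . \]
So the series converges. Since $\theta_{ij}\in E_i$, Lemma \ref{lem:h} shows that $\eta_i\to0$. The summand with $l=0$ is $\sum_jz_j\,m_2^i(\pi_i\theta_{ij},-)$, which tends to $\kappa$, and $\pi_id\iota_i=m^i_1$ tends to $0$. This proves the first claim.

Fix $i$ and $z\in D_\rho$. The operator $h_i\alpha_i(z)$ has norm at most $\frac12$ on $L^2$, so $1+h_i\alpha_i(z)$ is invertible on $L^2$. The inverse preserves smoothness, because $h_i$ gains one Sobolev derivative. By the perturbation lemma, $\delta_i(z)^2=0$ and $(A,\delta_i(z))$ computes the cohomology of the flat connection $d+\alpha_i(z)$.

The holonomy of this connection is a character pulled back from $\pi_1(T^k)$. Suppose that it is trivial, so that all periods of $\sum_jz_j\theta_{ij}$ lie in $2\pi\sqrt{-1}\,\mathbb{Z}$. Since $\diam\le1$, the group $\pi_1(M_i)$ is generated by loops of length at most $3$. The periods along such loops have modulus at most $3k\rho L<2\pi$, and therefore vanish. Thus the form is exact and $z=0$. For $z\neq0$ the character is therefore nontrivial. A torus has no cohomology with coefficients in a nontrivial character, so the second claim follows from the K\"unneth formula.

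Finally, let $z$ be formal. Then $1+h_i\alpha_i$ is invertible on $\Omega^\bullet(M_i)[[z]]$, and the perturbation lemma identifies $H^\bullet(A[[z]],\delta_i)$ with the cohomology of $d+\alpha_i$ on this space. Write $\theta_{ij}=\vartheta_j+du_j$, where the $\vartheta_j$ are the pull backs of a basis of invariant $1$-forms on $T^k$. Multiplication by $\exp(\sum_jz_ju_j)$ conjugates $d+\alpha_i$ to $d+\sum_jz_j\vartheta_j$.

Let $Z$ be a graded space of closed forms on $N$ that maps isomorphically onto $H^\bullet(N;\C)$. For the differential $d+\sum_jz_j\vartheta_j$, the inclusion
\[ \big(\Lambda^\bullet(\vartheta_1,\dots,\vartheta_k)\otimes Z\big)[[z]]\subset\Omega^\bullet(M_i)[[z]] \]
is a quasi-isomorphism modulo the ideal $(z)$. It is then one modulo every power of $(z)$, and hence in the inverse limit. The left hand side is a Koszul complex with cohomology $\vartheta_1\cdots\vartheta_k\otimes Z$. This proves the third claim.
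\end{proof}

\subsection{The Euler characteristic of the other factor}

\begin{theorem}\label{thm:euler}
Suppose that each $M_i$ is diffeomorphic to $N\times T^k$, with an arbitrary metric as above. Then $K$ fixes pointwise a $k$-dimensional subspace of $\R^n$ whose orthogonal complement $W$ satisfies
\[ \chi(N)=\sum_p(-1)^p\dim(\Lambda^pW)^K. \]
\end{theorem}

\begin{proof}
For $k=0$ this holds because $(A,m_1^i)$ computes $H^\bullet(N)$. Let $k\ge1$, and take $W$ and $B$ as in (\ref{eq:split}). By Proposition \ref{prop:family}, the differential $\delta_i$ satisfies the hypotheses of Lemma \ref{lem:koszul} when $i$ is large. Therefore
\[ (-1)^k\chi(N)=\chi\big(H^\bullet(A[[z]],\delta_i)\big)=(-1)^k\chi(B). \qedhere\]
\end{proof}

\section{Topological consequences}\label{sec:applications}

\subsection{Four-dimensional factors}\label{sub:four}

\begin{theorem}\label{thm:main}
Let $N$ be a closed oriented $4$-manifold with $b_1(N)=0$. If $N\times T^k$ is {\bf ANCO} for some $k\ge0$, then $b_2^+(N),\,b_2^-(N)\in\{0,1,3\}$. In particular, for every $n\ge4$ the manifold
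\[(\CP^2\#\CP^2)\times T^{n-4}\]
admits nonnegative sectional curvature but is not {\bf ANCO}.
\end{theorem}

\begin{proof}
Choose metrics $g_i$ on $M=N\times T^k$ with $\diam\le1$ and $\cR\ge-1/i$. We use the notation of \S\ref{sec:flat}, now with real coefficients. The space $W$ has dimension $4$. As $M$ is orientable, $K$ acts on $W$ through $\SO(W)$.

\medskip\noindent{\em Step 1: $B$ is concentrated in even degrees.} Theorem \ref{thm:euler} gives
\[ \chi(B)=\chi(N)=2+b_2(N)>0 . \]
If $K$ fixed a nonzero vector $w\in W$, then $B=\Lambda^\bullet(w)\otimes(\Lambda^\bullet w^\perp)^K$ would have Euler characteristic $0$. So $B^1=0$, and the Hodge star of $W$ shows that $B^3=0$. Consequently
\begin{equation}\label{eq:b2}
\dim B^2=b_2(N).
\end{equation}

\medskip\noindent{\em Step 2: all forms in $E_i$ are harmonic.} By (\ref{eq:split}) and Step 1,
\[ \dim E_i=2^k\dim B=2^k\big(2+b_2(N)\big)=\dim H^\bullet(M;\R). \]
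Since $E_i$ contains the harmonic forms, it consists of them.

\medskip\noindent{\em Step 3: comparison of intersection forms.} Orient $W$, and let $a^\pm$ be the dimension of the space of $K$-invariants in $\Lambda^2_\pm W$. Define symmetric bilinear forms on $A^2$ by
\[ Q_i(x,y)=\big\langle\theta_{i1}\wedge\dots\wedge\theta_{ik}\wedge\iota_ix\wedge\iota_iy,\ \iota_i\omega\big\rangle_{L^2},\qquad Q(x,y)=\langle v_1\wedge\dots\wedge v_k\wedge x\wedge y,\ \omega\rangle, \]
where $\omega=v_1\wedge\dots\wedge v_k\wedge\mathrm{vol}_W$. Proposition \ref{prop:group} shows that $Q_i\to Q$. We have $A^2=\Lambda^2(v_1,\dots,v_k)\oplus B^2$, and the first summand lies in the radical of $Q$. So the positive and negative indices of $Q$ are $a^+$ and $a^-$.

The form $\iota_i\omega$ is a harmonic $n$-form of norm $1$, hence a Riemannian volume form. The class of $\theta_{i1}\wedge\dots\wedge\theta_{ik}$ is the pull back of a generator of $H^k(T^k;\R)$. By Step 2, $\iota_i$ identifies $A^2$ with $H^2(M;\R)$. Under this identification, $Q_i$ is a nonzero multiple of the pull back of the intersection form along the surjection $H^2(M;\R)\to H^2(N;\R)$. After passing to a subsequence and possibly reversing the orientation of $N$, the indices of $Q_i$ are $b_2^+(N)$ and $b_2^-(N)$.

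A subspace on which $Q$ is definite is also definite for $Q_i$ when $i$ is large, with the same sign. Hence $a^\pm\le b_2^\pm(N)$. By (\ref{eq:b2}), both inequalities are equalities.

\medskip\noindent{\em Step 4: conclusion.} The group $K$ acts on each of the three-dimensional spaces $\Lambda^2_\pm W$ by rotations. If it fixes two independent vectors, then it also fixes their cross product. So $a^\pm\in\{0,1,3\}$.

The manifold $\CP^2\#\CP^2$ has $b_1=0$ and $b_2^+=2$. It carries a metric of nonnegative sectional curvature by a theorem of Cheeger \cite{Cheeger}, and so does its product with a flat torus.
\end{proof}

\begin{corollary}
The classes of closed {\bf ANSC} and closed {\bf ANCO} manifolds of dimension $n$ coincide if and only if $n\le3$.
\end{corollary}

\begin{remark}
Totaro \cite{Totaro} showed that $\CP^2\#\CP^2$ is the quotient of $S^3\times S^3$ by a free isometric action of $T^2$. Thus the base of a Riemannian submersion can fail to be {\bf ANCO} even when the total space has $\cR\ge0$.
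\end{remark}

\begin{corollary}\label{cor:four}
A closed simply connected {\bf ANCO} $4$-manifold is homeomorphic either to one of the rationally elliptic manifolds
\[ S^4,\qquad \CP^2,\qquad S^2\times S^2,\qquad \CP^2\#\overline{\CP}{}^2, \]
or to one of
\[ 3\CP^2,\qquad 3\CP^2\#\overline{\CP}{}^2,\qquad 3\CP^2\#3\overline{\CP}{}^2,\qquad 3(S^2\times S^2), \]
where $3X$ stands for $X\#X\#X$.
\end{corollary}

\begin{proof}
Up to sign, the intersection forms of these manifolds are all the unimodular forms whose indices lie in $\{0,1,3\}$. By Freedman's theorem \cite{Freedman}, a smooth closed simply connected $4$-manifold is determined up to homeomorphism by its intersection form.
\end{proof}

Our argument does not decide whether the last four types occur.

\subsection{The based loop space}

\begin{corollary}\label{cor:loops}
Let $M$ be a closed simply connected {\bf ANCO} manifold with $\chi(M)\neq0$. Let $K$ be the limit holonomy of a sequence of metrics on $M$ as in Theorem \ref{thm:model}, and regard $A=\Lambda^K$ as a dg algebra with zero differential. Then
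\[ \dim H^p(\Omega M;\R)\le\dim\mathrm{Tor}^A(\R,\R)^p\qquad\text{for all }p, \]
where $\Omega M$ is the based loop space and $p$ on the right is the total degree. In particular, $M$ is rationally elliptic if $K$ has the same invariant forms as the holonomy group of a compact simply connected symmetric space.
\end{corollary}

\begin{proof}
Since $\chi(A)=\chi(M)\neq0$, the group $K$ fixes no nonzero vector. So $A^1=0$, and the tensor coalgebra on $A^{>0}[1]$ is finite dimensional in each degree. Each structure $m^i$ defines a bar differential on it. The bar construction preserves quasi-isomorphisms, so the resulting cohomology is $H^\bullet(\Omega M;\R)$ by Chen's theorem \cite{Chen}.

By Theorem \ref{thm:model}, these differentials converge in each degree to the bar differential of $(A,\wedge)$. The inequality follows because the rank of a linear map is lower semicontinuous.

In the special case, $A$ is the algebra of parallel forms on the symmetric space $X$, which is a model for $X$. So the right hand side is $\dim H^p(\Omega X;\R)$. Simply connected homogeneous spaces are rationally elliptic, and for simply connected finite complexes ellipticity is equivalent to polynomial growth of the Betti numbers of the loop space \cite[\S\S32--33]{FHT}.
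\end{proof}

\appendix

\section{Small deformations of a Koszul complex}\label{app}

The following lemma is used in the proof of Theorem \ref{thm:euler}. It is an instance of the principle of conservation of number. Let $B$ be a finite dimensional graded complex vector space. Put $A=\Lambda^\bullet(v_1,\dots,v_k)\otimes B$ and $\kappa=\sum_jz_j\,v_j\wedge(-)$, and fix $\rho>0$.

\begin{lemma}\label{lem:koszul}
There is $\eta>0$ with the following property. Let $\delta\in\End^1(A)\otimes\cO_\rho$ satisfy $\delta^2=0$ and $\|\delta-\kappa\|<\eta$. Suppose that $(A,\delta(z))$ is acyclic for all $z\in D_\rho\setminus\{0\}$, and that $H^\bullet(A[[z]],\delta)$ is finite dimensional. Then
\[ \chi\big(H^\bullet(A[[z]],\delta)\big)=(-1)^k\chi(B). \]
\end{lemma}

\begin{proof}
The complex $(A\otimes\cO_\rho,\kappa)$ has a contraction onto $v_1\cdots v_k\otimes B$ whose homotopy $h$ is bounded. For $k=1$ one takes
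\[ h(f\,b)=0,\qquad h(f\,v_1b)=\frac{f-f(0)}{z_1}\,b, \]
where $f\in\cO_\rho$ and $b\in B$. In general one takes the tensor product of these contractions.

If $\eta$ is small, then $1+h(\delta-\kappa)$ is invertible. By the perturbation lemma, $H=H^\bullet(A\otimes\cO_\rho,\delta)$ is the cohomology of a differential on $v_1\cdots v_k\otimes B$. Thus $H$ is finite dimensional and $\chi(H)=(-1)^k\chi(B)$. It remains to show that the inclusion $A\otimes\cO_\rho\subset A[[z]]$ is a quasi-isomorphism.

The maximal ideals of the Banach algebra $\cO_\rho$ are the kernels of the evaluations at the points of $D_\rho$. Localize $(A\otimes\cO_\rho,\delta)$ at a point other than $0$. We obtain a bounded complex of finitely generated free modules over a local ring. It is acyclic modulo the maximal ideal, and hence acyclic. So the finite dimensional $\cO_\rho$-module $H$ is supported at $0$, and each $z_j$ acts nilpotently on it. The same is true of the finite dimensional $\C[[z]]$-module $H^\bullet(A[[z]],\delta)$. Therefore the cone $Y$ of the inclusion has finite dimensional cohomology, on which each $z_j$ is nilpotent.

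Put $Y_0=Y$, and let $Y_j$ be the cone of multiplication by $z_j$ on $Y_{j-1}$. By induction, each $H^\bullet(Y_j)$ is finite dimensional and all the variables act nilpotently on it. A nilpotent endomorphism of a nonzero space is not invertible. So if $H^\bullet(Y)\neq0$, then $H^\bullet(Y_k)\neq0$.

On the other hand, $z_1,\dots,z_k$ is a regular sequence in both $\cO_\rho$ and $\C[[z]]$, with quotient $\C$. Hence $Y_k$ is quasi-isomorphic to the cone of the identity of $(A,\delta(0))$, which is acyclic. We conclude that $H^\bullet(Y)=0$.
\end{proof}

\end{document}
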